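# Legendrian spheres with infinitely many formally trivial families in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct infinitely many Legendrian spheres in $\mathbb R^{2n+1}$ at which the parametric h-principle fails in every positive degree. The formally trivial classes in the homotopy groups of the space of Legendrians contain a free group of infinite rank in degree 1. In each degree $m\ge2$ they contain infinitely many copies of $\mathbb Z$ and of each stable stem $\pi_j^s$ with $j\le m/2-1$.

## 1. Introduction

Fix $n\ge2$ and give $\mathbb R^{2n+1}=J^1\mathbb R^n$ the contact structure $\xi=\ker(dz-y\,dx)$. Let $\mathrm{Leg}$ be the space of Legendrian embeddings $S^n\to\mathbb R^{2n+1}$, and let $\mathcal L=\mathrm{Leg}/\mathrm{Diff}(S^n)$. Let $\mathrm{FLeg}$ be the space of *formal* Legendrian embeddings: smooth embeddings with a homotopy of the differential, through monomorphisms, to a Lagrangian monomorphism into $\xi$. Define

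$$R_m(\Lambda)=\text{the image in }\pi_m(\mathcal L,\Lambda)\text{ of }\ker\big(\pi_m(\mathrm{Leg},\Lambda)\to\pi_m(\mathrm{FLeg},\Lambda)\big).$$

A nontrivial element of $R_m(\Lambda)$ is a family that is contractible formally, hence smoothly, but is not contractible through Legendrians, even after reparametrization.

### Previous results

Sabloff and Sullivan [SS] found, for each $n\ge2$, infinitely many Legendrian spheres carrying a smoothly contractible loop that is not Legendrian contractible. They also found loops whose order exceeds any given bound, on spheres depending on the bound. Okamoto and Poppr [OP] recently found an infinite family of smoothly contractible, Legendrian non-contractible loops of tori in the unit cotangent bundle of $\mathbb R^3$.

In dimension three, the first such loops are due to Kálmán [Ka]. They are already formally nontrivial [FMP1]. Casals–Gao [CG] and Casals–Ng [CN] found loops of links with infinite monodromy, and Golovko [Go] spun examples of this kind to higher dimensions. For higher homotopy groups in dimension three, see [FM, MA].

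In high dimensions, pseudoisotopy theory gives nontrivial families of Legendrians [EG], and Eliashberg and Kragh have announced results of this kind for the standard unknot. That method relies on a stable range, in which $m$ is small compared with $n$.

### The new result

**Theorem.** *For every $n\ge2$ there are infinitely many pairwise non-isotopic Legendrian spheres $\Lambda\subset\mathbb R^{2n+1}$, each with both of the following properties.*

1. *$R_1(\Lambda)$ contains a free group of infinite rank.*
2. *For every $m\ge2$, $R_m(\Lambda)$ contains a subgroup isomorphic to*
$$\bigoplus_{0\le j\le m/2-1}(\pi_j^s)^{\oplus\mathbb N},$$
*where $\pi_j^s$ is the $j$-th stable homotopy group of spheres. In particular, $R_m(\Lambda)$ has infinite rank.*

The image of $J$ contains elements of every finite order [Ad]. So each finitely generated abelian group embeds in $R_m(\Lambda)$ for all large $m$, already for one fixed sphere in $\mathbb R^5$.

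Part 1 implies the existence theorem of [SS]. To my knowledge, no Legendrian sphere was previously known to have $R_m\ne0$ for infinitely many $m$, or to have $R_m$ of infinite rank for some $m\ge2$.

### Method

We push a point around in the complement of the front of a Legendrian link. The cotangent sphere at that point gives a family of links, which sheaves detect (§§3–4). We then join the components to form a sphere. The obstruction to doing this in families is finitely generated, and the sheaf invariant survives (§5). The formal invariants are removed in §6.

Sheaves as Legendrian invariants come from [GKS, STZ], and their relation to generating families from [Sh]. They are used to detect loops in [CG]. Families of conormals appear in [OP]. The cusp connected sum comes from [EES], and a parametric version in dimension three is in [FMP2].

## 2. Sheaves and families

We use sheaves of spectra on manifolds. Write $\mathbb S$ for the sphere spectrum. Write $V_Z$ for the constant sheaf with stalk $V$ on a locally closed set $Z$, extended by zero. The microsupport of $F$ is $SS(F)$, and $SS^\infty(F)$ is its image in the cosphere bundle.

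We use gluing over open covers, base change, and facts (S1)–(S3) below. For their validity with these coefficients, see [RS] and [Ku, §§2–3].

**(S1)** [KS, 5.1.3, 5.3.3, 5.4.5] The microsupport of a cofibre lies in the union of the two microsupports. For an open set $O$ with smooth boundary, $SS^\infty(V_O)$ lies in the outward conormal. A sheaf on $P\times Q$ whose microsupport has zero $T^*P$-component is locally pulled back from $Q$. In particular, $SS^\infty(F)=\emptyset$ implies that $F$ is a local system.

**(S2)** [KS, 5.4.4, 5.4.13, 5.4.14]

- If $f$ is proper on the support of $F$, each covector in $SS(f_!F)$ pulls back to a covector in $SS(F)$ at some point of the fibre.
- If no nonzero covector in $SS(F)$ pulls back to zero under $f$, then $SS(f^*F)\subset f^*SS(F)$.
- If $SS(F)\cap-SS(G)$ lies in the zero section, then $SS(F\otimes G)\subset SS(F)+SS(G)$.

Embed $J^1M$ in $S^*(M\times\mathbb R)$ using the covectors $\tau(dz-y\,dx)$ with $\tau>0$. A smooth family $\mathbf L=(L_b)_{b\in S}$ of closed Legendrians in $J^1M$ has a Legendrian *trace* in $J^1(S\times M)$. In a local parametrization $(x,y,z)$ of the family, the $T^*S$-coordinate of the trace is $d_bz-y\,d_bx$.

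Let $\mathcal C(\mathbf L)$ be the category of sheaves on $S\times M\times\mathbb R$ with support proper over $S$ and with $SS^\infty$ in the trace. Since $\tau>0$, (S2) gives restriction functors to subfamilies.

**(S3)** [GKS, Theorem 3.7, Proposition 3.12] If $S$ is an interval, each restriction $\mathcal C(\mathbf L)\to\mathcal C(L_b)$ is an equivalence.

We call the resulting equivalences $\mathcal C(L_b)\simeq\mathcal C(L_{b'})$ *transport*. By (S1), transport does not change a sheaf over an open set above which the isotopy is constant.

**Definition.** Let $\mathbf L$ be a family over $(S^m,*)$. It is *extendable* if every $F\in\mathcal C(L_*)$ is the restriction of an object of $\mathcal C(\mathbf L)$. It is *stably extendable* if, for every $F$, some $F\oplus\bigoplus_iG_i$ is such a restriction. Here $G_i\in\mathcal C(L_i)$, and the $L_i$ are the components of $L_*$.

**Lemma 1.** *Both properties are invariant under free homotopy of families. A null-homotopic family is extendable.*

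*Proof.* We may take the homotopy smooth. It gives a Legendrian isotopy of traces in $J^1(S^m\times M)$ and an isotopy of $L_*$. Apply (S3) to both. Restriction functors commute, so transport commutes with restriction to $*$. By (S3) for the components, transport also respects the subcategories $\mathcal C(L_i)$. Finally, a constant family is extendable by pullback. ∎

### Saucers

If $0$ is a regular value of $h:M\to\mathbb R$, put

$$\Lambda(h)=\{(x,-\eta\,dh(x),-\tfrac23\eta^3):\eta^2=h(x)\}\subset J^1M,$$
$$\Omega(h)=\{(x,z):h(x)>0,\ -\tfrac23h^{3/2}\le z<\tfrac23h^{3/2}\}.$$

Then $SS^\infty(\mathbb S_{\Omega(h)})=\Lambda(h)$ by [KS, Example 5.3.4]. Exchanging $\le$ and $<$ replaces the microsupport by its antipode.

**Lemma 2.** *If $SS^\infty(F)\subset\Lambda(h)$ and $F$ vanishes off $\overline{\Omega(h)}$, then $F$ is the extension by zero of a local system on $\Omega(h)$.*

*Proof.* Restrict $F$ to a vertical line. By (S2), its nonzero microsupport consists of positive covectors over at most two points. So each stalk maps isomorphically to the stalk just above it. Hence $F$ vanishes on the upper sheet of the front, including the cusp edge. Near any other point of the lower sheet, (S1) shows that $F$ is pulled back from a vertical line. It is therefore locally constant on the closed upper side. ∎

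### Monodromy

A local system with stalk $V$ on a based space $X$ has monodromy maps

$$\rho:\pi_m(X)=\pi_{m-1}(\Omega X)\to\pi_{m-1}\mathrm{End}(V).$$

They are multiplicative for $m=1$, additive for $m\ge2$, and compatible with maps of local systems. If two classes extend to a map $S^m\times S^{m'}\to X$, their monodromies commute in the graded sense. On a wedge of spheres, local systems with stalk $V$ are classified by the monodromies of the spheres. These are arbitrary, except that they must be invertible for circles.

Call a local system on $S^d$ *triangular* if, for some splitting $V=V'\oplus V''$ and some $\nu\in\pi_{d-1}\mathrm{Map}(V',V'')$, its monodromy is $\nu$ (for $d\ge2$) or $1+\nu$ (for $d=1$). It is then the fibre of the map $V'_{S^d}\to V''_{S^d}[1]$ given by the reduced cohomology class $\pm\nu$.

## 3. A Radon transform

Let $Y=\mathbb R^n\times(0,\infty)$, with points $u=(a,r)$. Each ray in $T_u^*Y$ is spanned by a unique covector $\theta=x\,da-\eta\,dr$ with $|x|^2+\eta^2=r$. Define

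$$\chi:S^*Y\to J^1\mathbb R^n,\qquad \chi(u,\theta)=\big(x,\ a+2\eta x,\ a\cdot x-\tfrac23\eta^3\big).$$

Direct calculation gives $\chi^*(dz-y\,dx)=x\,da-\eta\,dr$. Moreover $x\cdot y-z=2\eta|x|^2+\frac23\eta^3$ is strictly increasing in $\eta$. So $(x,y,z)$ determines $\eta$, and then $a$ and $r$. Thus $\chi$ is an open contact embedding.

Let $\Omega\subset Y\times\mathbb R^{n+1}$ be given by

$$r>|x|^2,\qquad -\tfrac23(r-|x|^2)^{3/2}\le z-a\cdot x<\tfrac23(r-|x|^2)^{3/2}.$$

Let $\Omega'$ be the set with $\le$ and $<$ exchanged. By the saucer formula, the nonzero covectors of $SS(\mathbb S_\Omega)$ are the positive multiples of

$$d(z-a\cdot x)+\eta\,d(r-|x|^2)=-\theta+(dz-y\,dx),\qquad (x,y,z)=\chi(u,\theta).\tag{1}$$

Both components of such a covector are nonzero. With $\pi_1,\pi_2$ the two projections, define

$$\Phi(E)=\pi_{2!}(\mathbb S_\Omega\otimes\pi_1^*E),\qquad \Psi(F)=\pi_{1!}(\mathbb S_{\Omega'}\otimes\pi_2^*F)[n+1].$$

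We also apply $\Psi$ with parameters. By base change, it commutes with restriction of parameters.

**Lemma 3.**

(a) *If $E$ has compact support, so does $\Phi E$, and $SS^\infty(\Phi E)\subset\chi(SS^\infty E)$.*

(b) *If $F\in\mathcal C(\mathbf L)$, then $\Psi F$ is a local system on $\{(b,u):L_b\cap\chi(S_u^*Y)=\emptyset\}$.*

(c) *$\Psi\Phi\simeq\mathrm{id}$.*

*Proof.* Both components of (1) are nonzero, so the tensor estimate in (S2) applies. The pushforwards are proper on the supports.

For (a), a covector (1) contributes only if $-\theta$ is cancelled by a covector of $SS(E)$. For (b), a nonzero contribution requires the $\mathbb R^{n+1}$-components of nonzero covectors of $SS(\mathbb S_{\Omega'})$ and $SS(F)$ to cancel. That gives a point of $L_b\cap\chi(S_u^*Y)$.

For (c), the kernel of $\Psi\Phi$ on $Y\times Y$ has stalks $\Gamma_c(\Omega_u\cap\Omega'_{u'};\mathbb S)[n+1]$. Apply (b) to $\mathbb S_\Omega$ and the family of pairwise disjoint spheres $\chi(S_u^*Y)$. This shows that the kernel is locally constant on the complement of the diagonal, which is connected.

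For $u=(0,1)$ and $u'=(0,2)$, the intersection is $\Omega_u$. This set is fibred in half-open intervals, so the stalk is zero. Over the diagonal, the intersections form a trivial bundle of open $(n+1)$-balls. The kernel is therefore the constant sheaf $\mathbb S$ on the diagonal. ∎

## 4. A family of links

Let $B=S^1\vee S^1\vee S^2$. Let $\mathcal P$ be the local system on $B$ with stalk $\Sigma_+^\infty\Omega B$ that comes from the path fibration. Applying the monodromy of $\alpha\in\pi_m(B)$ to the unit gives the stable Hurewicz image

$$\mathrm{hur}(\alpha)\in\pi_{m-1}\Sigma^\infty_+\Omega B.$$

For $m=1$ this is $\alpha\in\mathbb Z[\pi_1B]$. Call $\alpha$ *visible* if $m=1$ and $\alpha\ne1$, or if $m\ge2$ and $\mathrm{hur}(\alpha)\ne0$.

We first realize $\mathcal P$ using a sheaf whose microsupport lies in a union of spheres.

**Lemma 4.** *There exist:*

- *open convex sets $O_1,\dots,O_l\Subset O_0\Subset Y$ with smooth, pairwise transverse boundaries;*
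- *a piecewise smooth map $\iota:B\to U$, where $U$ is a component of $O_0\setminus\bigcup\partial O_i$;*
- *a sheaf $A$ on $Y$ with $SS^\infty(A)$ in the outward conormals of $O_1,\dots,O_l$;*

*such that $\mathcal P$ is a direct summand of $\iota^*A$. The number $l$ can be taken arbitrarily large.*

*Proof.* **Step 1: reduction to triangular systems.** Let $V$ be the stalk of $\mathcal P$. For $g\in\pi_0\mathrm{Aut}(V)$ and $s\in\pi_1\mathrm{End}(V)$ we have the following identities on $V\oplus V$. The first is Whitehead's, with $e_{ij}$ the elementary matrices.

$$\begin{pmatrix}g&0\\0&g^{-1}\end{pmatrix}=e_{12}(g)\,e_{21}(-g^{-1})\,e_{12}(g)\,e_{12}(-1)\,e_{21}(1)\,e_{12}(-1),$$

$$\begin{pmatrix}s&0\\0&-s\end{pmatrix}=e_{21}(-1)\begin{pmatrix}0&s\\0&0\end{pmatrix}e_{21}(1)+\begin{pmatrix}0&-s\\0&0\end{pmatrix}+\begin{pmatrix}0&0\\s&0\end{pmatrix}.$$

Let $B'$ be a wedge of twelve circles and three 2-spheres, and let $B\to B'$ be the pinch map matching these identities. We obtain a local system $\mathcal V$ on $B'$, triangular on each sphere, whose pullback to $B$ has $\mathcal P$ as a summand.

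**Step 2: placing $B'$ in $Y$.** For each sphere $S^d$ of $B'$ choose a ball $D\Subset Y$, with the balls disjoint. In $D$ choose a flat round disc of codimension $d$, with boundary $\Sigma\cong S^{n-d}$. The Pontryagin–Thom construction on the open disc gives a map $\kappa_D:Y\setminus\Sigma\to S^d$. It is constant outside a compact subset of $D$ and has degree one on a meridian of $\Sigma$.

Together these maps give $\kappa:Y\setminus\bigcup\Sigma\to B'$. The meridians, joined to a base point, give a map $\iota'$ from $B'$ with $\kappa\iota'\simeq\mathrm{id}$.

**Step 3: extension across one $\Sigma$.** Cover $\Sigma$ by finitely many open balls $C_j$, whose union $N$ has closure in $D\setminus\iota'(B')$. For each nonempty intersection $C_I=\bigcap_{j\in I}C_j$ choose a nonempty open convex set $O_I\Subset C_I$ with smooth boundary. By descending induction on $I$, arrange that $O_{I'}\Subset O_I$ whenever $I'\supsetneq I$. Small translations make the boundaries pairwise transverse. If $C_I=\emptyset$, put $O_I=\emptyset$.

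Write $\mathcal V|_{S^d}$ as the fibre of $c:V'_{S^d}\to V''_{S^d}[1]$. Taking colimits over nonempty $I$ gives

$$\mathcal H:=\operatorname{colim}_I V''_{O_I}\longrightarrow\operatorname{colim}_I V''_{C_I}=V''_N.$$

This map is an equivalence on global sections, because an inclusion of nonempty open convex sets is an equivalence on compactly supported cohomology.

Put $T=Y\setminus N$ and $J=\operatorname{cofib}(\mathcal H\to V''_Y)$. The induced map $J\to V''_T$ is an equivalence on global sections, and also after restriction to $T$. Hence $\kappa_D^*c:V'_Y\to V''_T[1]$ lifts to a map $V'_Y\to J[1]$. Its fibre $A_D$ restricts to $\kappa_D^*\mathcal V$ on $T$. By (S1), $SS^\infty(A_D)$ lies in the outward conormals of the $O_I$.

**Step 4: gluing.** Glue the sheaves $A_D|_D$ to $\kappa^*\mathcal V$ on $Y\setminus\bigcup\overline N$, and call the result $A$. Let $\iota$ be the pinch map followed by $\iota'$. List all the nonempty $O_I$ as $O_1,\dots,O_l$, adding further small balls if desired. Take $O_0$ large. ∎

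Let $p=\iota(*)$. Choose a ball $D_0\Subset U$ around $p$ and a point $q\in D_0\setminus\iota(B)$. Let $K\subset S^*Y$ be the union of the outward conormals of $O_0,\dots,O_l$. Define

$$\lambda(b)=\chi\big(K\cup S_q^*Y\cup S^*_{\iota(b)}Y\big),\qquad b\in B.$$

This is a family of Legendrian links with $k=l+3$ components. Put $L=\lambda(*)$.

The conormal of a convex body is Legendrian isotopic to a cotangent sphere: deform the body to a round ball and shrink its radius to zero. So each component of $L$ is Legendrian isotopic to the saucer $\chi(S^*_{(0,1)}Y)=\Lambda(1-|x|^2)$.

**Proposition 5.** *If $\alpha\in\pi_m(B)$ is visible, then $\lambda\circ\alpha$ is not stably extendable.*

*Proof.* **The test sheaf.** Choose a base point $o\in D_0$ off the segment $[p,q]$. The sheaf $A$ is constant on $D_0$. Let $v\in\pi_0A_o$ be the unit of the summand $\Sigma^\infty_+\Omega B$. Take the triangular system on $S^n$ with

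$$V'=\mathbb S[1-n],\qquad V''=A_o,\qquad \nu=v\in\pi_{n-1}\mathrm{Map}(V',V'').$$

Pull it back by the Pontryagin–Thom map $D_0\setminus\{p,q\}\to S^n$ of the open segment $(p,q)$. Choose this map constant near $o$ and near $\partial D_0$. Glue the result to $A\oplus\mathbb S[1-n]$ outside $D_0$. This gives a sheaf $E^\circ$ on $Y\setminus\{p,q\}$ with a cofibre sequence

$$A\to E^\circ\to\mathbb S[1-n].\tag{2}$$

Let $E$ be the extension by zero of its restriction to $O_0\setminus\{p,q\}$. By Lemma 3(a), $\Phi E\in\mathcal C(L)$.

On $X=U\setminus\{p,q\}$ the sheaf $E$ is a local system. Let $\mu_p,\mu_q\in\pi_n(X,o)$ be small spheres around $p$ and $q$, joined to $o$ inside $D_0$. Orient them so that

$$\rho_E(\mu_p)=\rho_E(\mu_q)=\nu.$$

**An extension gives a commutation relation.** Represent $\iota_*\alpha$ by a smooth based map $a:S^m\to U\setminus\{q\}$. Suppose that $\Phi E\oplus\bigoplus G_i$ extends to a sheaf $\widetilde F$ over the corresponding family. By Lemma 3, $\Psi\widetilde F$ is a local system on

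$$Z=\{(b,u)\in S^m\times U:u\ne a(b),\ u\ne q\}.$$

The space $Z$ is a fibre bundle over $S^m$ with fibre $X$. On that fibre the local system is $E\oplus\bigoplus\Psi G_i$.

Each $\Psi G_i$ has zero monodromy on $\mu_p$. Indeed, if $L_i\neq\chi(S_p^*Y)$, then $\Psi G_i$ is locally constant near $p$ by Lemma 3(b). If $L_i=\chi(S_p^*Y)$, then Lemma 2, after a shear, shows that $G_i$ is $\Phi$ of a skyscraper sheaf at $p$. In that case $\Psi G_i$ vanishes on $X$. The same argument applies at $q$. So $\mu_p$ and $\mu_q$ both act on $\Psi\widetilde F$ by $\nu\oplus0$.

Let $w$ range over a small sphere centred at $0\in\mathbb R^{n+1}$. There are two maps $S^m\times S^n\to Z$:

$$(b,w)\mapsto(b,a(b)+w),\qquad (b,w)\mapsto(b,q+w).$$

On $S^n$ they give $\mu_p$ and $\mu_q$, up to sign. On $S^m$ they give classes $\sigma_p,\sigma_q\in\pi_m(Z)$ of sections. Hence $\rho(\sigma_p)$ and $\rho(\sigma_q)$ both commute with $\nu\oplus0$ in the graded sense.

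The class $\sigma_p\sigma_q^{-1}$ comes from some $\tilde\alpha\in\pi_m(X)$. Projecting $Z\to U$ shows that $\tilde\alpha$ maps to $\iota_*\alpha\in\pi_m(U)$. Restricting the commutation relation to the summand $E$ gives

$$\rho_E(\tilde\alpha)\,\nu=\pm\,\nu\,\rho_E(\tilde\alpha),\tag{3}$$

with sign $+$ when $m=1$.

**The contradiction.** Apply (3) to the generator of the summand $\mathbb S[1-n]$ of $E_o$. The map $\nu$ sends this generator to $v$. Since $A$ is a local system on all of $U$, the first arrow in (2) shows that the left side is $\rho_A(\iota_*\alpha)v=\mathrm{hur}(\alpha)$.

The map $\nu$ factors through the constant quotient in (2). So the right side is $v$ when $m=1$ and $0$ when $m\ge2$. In both cases $\alpha$ is not visible. ∎

## 5. From links to spheres

### Pulling out fingers

Translate in $x_1$ so that $\chi(S^*Y|_{\overline{O_0}})$ lies in $H=\{x_1<-1\}$. Write $x=(x_1,x')$, and put

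$$f(s)=1-(s+3)^2,\qquad c_i=(3i,0,\dots,0)\in\mathbb R^{n-1}.$$

For each component $L_i$, choose a contact isotopy, compactly supported in $H$, whose end map $\psi_i$ takes $\Lambda(f(x_1)-|x'-c_i|^2)$ to $L_i$. Put

$$\gamma_i=\psi_i\big(\{x_1\ge-2,\ x'=c_i,\ y=0,\ z=0\}\big).$$

This is an isotropic ray meeting $L_i$ only at its endpoint. Since $1+n<2n+1$, we can perturb the $\psi_i$ away from the saucers so that the sets $L_i\cup\gamma_i$ are pairwise disjoint. Put $\gamma=\bigcup\gamma_i$.

Choose functions $f_{\epsilon,t}\le1$, smooth in $(\epsilon,t)\in(0,\epsilon_0]\times[0,1]$, with these properties:

- $f_{\epsilon,0}=f$, and $f_{\epsilon,t}=f$ on $(-\infty,-2-\epsilon]$.
- $f_{\epsilon,t}$ is positive on $(-4,-2+4t)$, has simple zeros at the two ends, and is negative elsewhere.
- On $[-2-\epsilon,-1]$ we have $f_{\epsilon,t}\le3\epsilon$, with derivative bounded independently of $\epsilon$ and $t$.
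- On $[0,\infty)$ the function $f_{\epsilon,1}$ is independent of $\epsilon$.

Define

$$L^{\epsilon,t}=\bigcup_i\psi_i\,\Lambda\big(f_{\epsilon,t}(x_1)-|x'-c_i|^2\big).$$

By the formula for $\Lambda(h)$, the part of the $i$-th component in $H$ lies within distance $O(\sqrt\epsilon)$ of $L_i\cup\gamma_i$. So these are embedded links when $\epsilon_0$ is small. We have $L^{\epsilon,0}=L$. Put $L'=L^{\epsilon_0,1}$.

Let $\mathcal M$ be the space of unparametrized Legendrian links. Let $\mathcal M_0$ be the space of Legendrian embeddings $L'\to\mathbb R^{2n+1}$ that are the identity on $L'\cap\{x_1\ge0\}$ and send the rest into $\{x_1<0\}$. We identify the base points $L$ and $L'$ of $\mathcal M$ along the path $L^{\epsilon_0,t}$.

**Lemma 6.** *For $d=1,2$ there is a homomorphism $o_d$ from $\pi_d(B)$ to a finitely generated abelian group such that $\lambda_*(\ker o_d)$ lies in the image of $\pi_d(\mathcal M_0)\to\pi_d(\mathcal M)$.*

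*Proof.* Let $\Pi_d=\pi_d(\mathrm{Cont}_c(H),\mathrm{Cont}_c(H\setminus L))$, formed using smooth families with uniformly compact supports. Its elements are families $(\phi_u)_{u\in D^d}$ that equal the identity at a boundary base point and are the identity near $L$ for all $u\in\partial D^d$. Composition makes $\Pi_d$ a group, abelian for $d=2$. The assignment $\phi\mapsto(\phi_u(L))_u$ is a homomorphism $\Pi_d\to\pi_d(\mathcal M)$.

Every class in $\lambda_*\pi_d(B)$ lifts to $\Pi_d$. Indeed, extend the motion of $p$ to a family of compactly supported diffeomorphisms of $U\setminus\{q\}$ that are translations near $p$. Lift them to $S^*Y$ and conjugate by $\chi$.

The group $\pi_1(B)$ is free and $\pi_2(B)$ is free abelian. So $\lambda_*$ lifts to a homomorphism $\pi_d(B)\to\Pi_d$, and it suffices to define $o_d$ on $\Pi_d$.

**The obstructions.** The manifold $H\setminus L$ is simply connected, since $L$ has codimension at least three. Its second homotopy group equals $H_2(H\setminus L)$, which is finitely generated.

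For $d=2$, the family $\phi_u(\gamma_i)$, $u\in\partial D^2$, is a loop of paths with fixed ends. These loops define a homomorphism $o_2:\Pi_2\to\pi_2(H\setminus L)^k$.

For $d=1$, let $\phi_1$ be the end map. In the standard trivialization of $\xi$, the derivative $d\phi_1|_\xi$ along $\gamma_i$ is a loop of conformally symplectic matrices. The winding numbers define $o_1:\Pi_1\to\mathbb Z^k$. This is a homomorphism by the chain rule and the simple connectivity of $H$.

Suppose $o_d(\phi)=0$. We deform the boundary family inside $\mathrm{Cont}_c(H\setminus L)$ until it is the identity near $\gamma$.

**Fixing the arcs.** Arcs are subcritical because $n\ge2$. Gromov's parametric, relative h-principle [EM, §12.4] says that the space of their isotropic embeddings in $H\setminus L$, fixed near the ends, is weakly equivalent to the space of formal isotropic embeddings.

By general position, the inclusion of smooth embeddings of arcs into immersions is 2-connected in dimension at least five. So on $\pi_0$ and $\pi_1$ we may pass to formal isotropic immersions. These are $k$-tuples of paths with fixed ends in $(H\setminus L)\times S^{2n-1}$.

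The space of isotropic arcs is therefore connected, with fundamental group $\pi_2(H\setminus L)^k$. Hence the family $\phi_u|_\gamma$, $u\in\partial D^d$, is null-homotopic. By contact isotopy extension, we may assume that these $\phi_u$ fix $\gamma$ pointwise.

**Fixing their neighbourhoods.** Consider germs of contactomorphisms that fix $\gamma_i$ pointwise and are the identity near its ends. Use $\psi_i$ and a translation to identify $\gamma_i$ with part of the $x_1$-axis. Conjugate the germs by the contact dilations

$$(x_1,x',y_1,y',z)\mapsto(x_1,sx',s^2y_1,sy',s^2z),$$

and let $s\to0$. The limit exists smoothly because the derivative of each germ preserves $T\gamma\subset T\gamma^\perp\subset\xi$. This deforms the space of germs onto the germs that commute with the dilations. Those correspond bijectively, through their action on $T\gamma^\perp/T\gamma$, to based loops of conformally symplectic matrices of size $2n-2$.

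The remaining obstruction thus lies in $\pi_d(U(n-1))^k$. For $d=2$ this group is zero. For $d=1$ the obstruction is $o_1(\phi)=0$. So the germs deform to the identity. Cutting off contact Hamiltonians realizes this deformation in $\mathrm{Cont}_c(H\setminus L)$.

**Conclusion.** For small $\epsilon$, the boundary maps $\phi_u$ now fix $L^{\epsilon,t}$ pointwise for all $t$. So $\phi_u(L^{\epsilon,t})$ is a homotopy from the original sphere to the sphere $\phi_u(L^{\epsilon,1})$. The path $L^{\epsilon',1}$, $\epsilon\le\epsilon'\le\epsilon_0$, lifts to $\mathcal M_0$, and then so does this last sphere. The square of links $L^{\epsilon',t}$ shows that the identifications of base points agree. ∎

### The connected sum

Over $\{x_1\ge0\}$ the link $L'$ equals $\Lambda(h_0)$, where $\{h_0\ge0\}$ consists of $k$ half-balls reaching to $x_1=2$. Choose $h_1\ge h_0$, with $0$ a regular value and $h_1=h_0$ for $x_1\le1$, so that $\{h_1\ge0\}$ is a boundary connected sum of these half-balls. Arrange also that $x_1$ has a unique, nondegenerate global maximum on $\Lambda(h_1)$.

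Replace $\Lambda(h_0)$ by $\Lambda(h_1)$. This turns $L'$ into a connected sum of its $k$ components, which is a Legendrian sphere $\Lambda$. **This is the sphere in the Theorem.** The same replacement defines a map

$$\#:\mathcal M_0\to\mathrm{Leg}.$$

Let $Q_i\in\mathcal C(L'_i)$ be the transport of the saucer sheaf along the isotopy defining $\psi_i$. Over $\{x_1>0\}$ it is the constant sheaf $\mathbb S$ on the $i$-th component of $\Omega(h_0)$.

**Lemma 7.** *Let $\beta:S^m\to\mathcal M_0$ be a smooth based family. If $\#\beta$ is extendable, then $\beta$ is stably extendable.*

*Proof.* Over $\{x_1>0\}$, the complements of $\overline{\Omega(h_0)}$ and $\overline{\Omega(h_1)}$ are connected and unbounded. Our sheaves vanish on the relevant complement, so Lemma 2 applies. The components of $\Omega(h_0)$ over this half-space are contractible, and so is $\Omega(h_1)$.

Let $F\in\mathcal C(L')$. Over $\{x_1>0\}$ it is constant on each component of $\Omega(h_0)$, with stalks $V_1,\dots,V_k$. Put

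$$V=\bigoplus_jV_j,\qquad G_i=Q_i\otimes\bigoplus_{j\ne i}V_j.$$

Then $F\oplus\bigoplus G_i$ is isomorphic to $V_{\Omega(h_0)}$ over $\{x_1>0\}$. Glue its restriction to $\{x_1<1\}$ to $V_{\Omega(h_1)}$ along the slab $\{0<x_1<1\}$. This gives $F^\#\in\mathcal C(\Lambda)$.

Extend $F^\#$ over the family $\#\beta$. By Lemma 2, over $\{x_1>0\}$ the extension is $\mathcal W\boxtimes\mathbb S_{\Omega(h_1)}$ for a local system $\mathcal W$ on $S^m$. Replace this piece by $\mathcal W\boxtimes\mathbb S_{\Omega(h_0)}$, which agrees with it on the slab. The result lies in $\mathcal C(\beta)$. At the base point this replacement undoes the first one, so the restriction there is $F\oplus\bigoplus G_i$. ∎

Lemma 1, Proposition 5 and Lemma 7 together give the following.

**Corollary 8.** *If $\beta\in\pi_m(\mathcal M_0)$ maps to $\lambda_*\alpha\in\pi_m(\mathcal M)$ and $\alpha$ is visible, then $\#\beta$ is nontrivial in $\pi_m(\mathcal L,\Lambda)$.*

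## 6. Proof of the Theorem

### Formal invariants

Let $\mathrm{Emb}$ be the space of smooth embeddings $S^n\to\mathbb R^{2n+1}$. We need two facts.

**(F1)** All embeddings in $\#(\mathcal M_0)$ meet a half-space $\{x_1\ge c\}$ in the same small standard disc, around the maximum of $x_1$. Hence $\mathcal M_0\to\mathrm{Emb}$ factors, up to weak equivalence, through the space of long knots $\mathbb R^n\to\mathbb R^{2n+1}$. For $n\ge2$ this is a connected H-space [Bu]. Its fundamental group is therefore abelian and acts trivially on its $\pi_2$.

**(F2)** The homotopy fibre of $\mathrm{FLeg}\to\mathrm{Emb}$ is the space of sections of a fibration over $S^n$ with fibre

$$P=\operatorname{hofib}\big(U(n)\to V_n(\mathbb R^{2n+1})\big).$$

The Stiefel manifold is $n$-connected, so $\pi_1P=\mathbb Z$. All homotopy groups of $P$ are finitely generated. The section space fibres over $P$ with fibre $\Omega^nP$. So its $\pi_1$ is solvable and its $\pi_2$ is finitely generated.

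### Part 1

The commutator subgroup $\Gamma$ of $\pi_1(B)$ is free of infinite rank and lies in $\ker o_1$. By Lemma 6 and freeness, $\lambda_*|_\Gamma$ lifts to a homomorphism $\Gamma\to\pi_1(\mathcal M_0)$. By Corollary 8, the composite $\Gamma\to\pi_1(\mathcal L)$ is injective.

By (F1) and (F2), the image of $\Gamma$ in $\pi_1(\mathrm{FLeg})$ is solvable. Some term of the derived series of $\Gamma$ therefore has trivial image. That term is free of infinite rank and embeds in $R_1(\Lambda)$.

### Part 2

We use the following fact twice.

$(*)$ A homomorphism from a free abelian group of infinite rank to a finitely generated abelian group vanishes on a direct summand of infinite rank.

To see this, lift the homomorphism through a surjection from some $\mathbb Z^s$, and take the kernel of the lift.

We have $\pi_2(B)=\mathbb Z[\pi_1B]$. By $(*)$, $\ker o_2$ contains a primitive element $\zeta$. Choose $1\ne g\in\Gamma$. After replacing $g$ by a power, the elements $g^i\zeta$, $i\ge0$, have disjoint supports. They then form a basis of a direct summand $C\subset\pi_2(B)$.

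By Lemma 6, $\lambda_*g$ and $\lambda_*\zeta$ have lifts $\hat g\in\pi_1(\mathcal M_0)$ and $\hat\zeta\in\pi_2(\mathcal M_0)$. The assignment $g^i\zeta\mapsto\hat g^i\hat\zeta$ lifts $\lambda_*|_C$ to $\pi_2(\mathcal M_0)$.

By (F1), all the classes $\hat g^i\hat\zeta$ have the same image in $\pi_2(\mathrm{Emb})$. By (F2), the image of $C$ in $\pi_2(\mathrm{FLeg})$ is then finitely generated. By $(*)$, a direct summand $C'\subset C$ of infinite rank has trivial image there.

Let $W=\bigvee_{\mathbb N}S^2$. A basis of $C'$ and its lift define maps

$$w:W\to B,\qquad \hat w:W\to\mathcal M_0.$$

The maps $\lambda w$ and $\hat w$ are homotopic in $\mathcal M$. The map $\#\hat w$ is null-homotopic in $\mathrm{FLeg}$, since it is so on each sphere. Thus $\#\hat w$ induces a homomorphism

$$\pi_m(W)\to R_m(\Lambda)\qquad\text{for every }m\ge2.\tag{4}$$

Let $\beta$ lie in its kernel. By Corollary 8, $\mathrm{hur}(w_*\beta)=0$. The universal cover $\widetilde B$ is homotopy equivalent to a wedge of 2-spheres, and $C'$ is a summand of its $\pi_2$. So $W$ is a homotopy retract of $\widetilde B$, and $\Omega W$ is a homotopy retract of $\Omega B$. It follows that the adjoint $S^{m-1}\to\Omega W$ of $\beta$ is stably null-homotopic.

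By the Hilton–Milnor theorem [Wh, Ch. XI], $\Omega W$ is a weak product of spaces $\Omega S^{d_\omega}$, indexed by basic Whitehead products $\omega$. Every dimension $d\ge2$ occurs infinitely often. Write

$$\beta=(\beta_\omega)\in\bigoplus_\omega\pi_m(S^{d_\omega}).$$

Project to one factor, suspend, and apply the evaluation map $\Sigma\Omega S^{d_\omega}\to S^{d_\omega}$. This shows that each $\beta_\omega$ is stably trivial.

By Freudenthal's theorem, $\pi_m(S^d)\to\pi^s_{m-d}$ is an isomorphism when $m\le2d-2$. So (4) is injective on the sum of the factors with $d_\omega\le m\le2d_\omega-2$. Putting $j=m-d_\omega$, this sum is

$$\bigoplus_{0\le j\le m/2-1}(\pi_j^s)^{\oplus\mathbb N}.$$

### Infinitely many isotopy classes

We now use rational coefficients and the following result of Li [Li, §1.2]. Suppose a closed, chord-generic Legendrian in $J^1\mathbb R^n$ carries a compactly supported sheaf $F$ with perfect stalks and microlocal rank one. Then it has at least $\dim\mathrm{Ext}^*(F,F)$ Reeb chords.

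Let $Q=\bigoplus_iQ_i\otimes\mathbb Q$. Glue it to $\mathbb Q_{\Omega(h_1)}$ as in Lemma 7. This gives such a sheaf $F$ on the connected Legendrian $\Lambda$. Mayer–Vietoris for the cover $\{x_1<1\}$, $\{x_1>0\}$ gives a cofibre sequence

$$R\mathrm{End}(F)\to R\mathrm{End}(Q)\to\mathbb Q^{k-1}.\tag{5}$$

Transport $Q$ back to $L$. By Lemma 2 and (S3), every rational object of $\mathcal C(L_i)$ is a sum of shifts of $Q_i\otimes\mathbb Q$. Suppose $L_i$ is the image of the conormal of $O_i$. Then $\Phi(\mathbb Q_{O_i})$ is a single shift of $Q_i\otimes\mathbb Q$, since $\Psi\Phi(\mathbb Q_{O_i})=\mathbb Q_{O_i}$ has rank one on $O_i$.

For $1\le i\le l$, the nonzero map $\mathbb Q_{O_i}\to\mathbb Q_{O_0}$ remains nonzero under $\Phi$, by Lemma 3(c). Counting these maps and the $k$ identity maps gives $\dim\mathrm{Ext}^*(Q,Q)\ge k+l$. By (5), $\dim\mathrm{Ext}^*(F,F)>l$.

Transport preserves microlocal rank and Ext groups. So every chord-generic Legendrian isotopic to $\Lambda$ has more than $l$ Reeb chords. Since $l$ can be arbitrarily large, the spheres $\Lambda$ fall into infinitely many Legendrian isotopy classes. ∎
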